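\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vE}{\mathcal E}
\newcommand{\vH}{\mathcal H}
\newcommand{\vP}{\mathcal P}
\newcommand{\vK}{\mathcal K}
\newcommand{\vQ}{\mathcal Q}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Toral eigenfunctions on convex hypersurfaces]
{Restriction of toral eigenfunctions to convex hypersurfaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $d\ge 2$, the restrictions of $L^2$-normalized eigenfunctions of the flat torus $\TT^d$ to a smooth positively curved hypersurface are uniformly bounded in $L^2$. The matching lower bound is shown to hold for almost every small random perturbation of such a hypersurface.
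\end{abstract}

\maketitle

\section{Introduction and statements}

Let $\varphi_\lambda$ be a Laplace eigenfunction of frequency $\lambda$ on a compact Riemannian manifold $M$, and let $\Sigma\subset M$ be a smooth hypersurface. By a theorem of Burq, G\'erard and Tzvetkov \cite{BGT},
\[
 \|\varphi_\lambda\|_{L^2(\Sigma)}\ll\lambda^{1/4}\|\varphi_\lambda\|_{L^2(M)} .
\]
The exponent drops to $1/6$ when $\Sigma$ is \emph{positively curved}, meaning that its second fundamental form is definite \cite{BGT,Hu}. Neither exponent can be lowered on the round sphere.

Much more is true on $\TT^d=\R^d/\Z^d$, where the eigenfunctions are the sums
\[
 \varphi_\lambda(x)=\sum_{n\in\Z^d,\ |n|=\lambda}\widehat\varphi(n)e(n\cdot x),\qquad e(z)=e^{2\pi iz}.
\]
Bourgain and Rudnick \cite{BR1} obtained, for $d=2,3$ and $\Sigma$ of non-zero curvature, the two-sided estimate
\begin{equation}\label{twosided}
 c\|\varphi_\lambda\|_2\le\|\varphi_\lambda\|_{L^2(\Sigma)}\le C\|\varphi_\lambda\|_2\qquad(\lambda\text{ large}).
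\end{equation}
The full proof appears in \cite{BR2}, for real analytic $\Sigma$. They conjectured \eqref{twosided} in all dimensions. For $d\ge4$ and positively curved $\Sigma$ they announced an upper bound $\lambda^{\rho(d)}$ with some $\rho(d)<1/6$.

Hezari and Rivi\`ere \cite{HR} verified the conjecture along a density one subsequence of an orthonormal basis. Inequalities of this kind for general measures are studied in \cite{BGSZ}, and power savings for flat hypersurfaces are given in \cite{ZZ}. The closest result to ours is due to Demeter \cite{De}, who proved the upper bound in \eqref{twosided} when $d=4$ and $\Sigma$ is a piece of the paraboloid. He also indicates an extension to the paraboloid for $d=5$, and describes obstacles to his method from $d=6$ on.

We establish the upper bound in every dimension, so that one may take $\rho(d)=0$.

\begin{theorem}\label{thm1}
Let $d\ge2$ and let $\Sigma\subset\TT^d$ be a compact smooth positively curved hypersurface, possibly with boundary. There is a constant $C=C(\Sigma)$ such that every eigenfunction of the Laplacian on $\TT^d$ satisfies
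\[
 \|\varphi_\lambda\|_{L^2(\Sigma)}\le C\|\varphi_\lambda\|_2 .
\]
\end{theorem}

A single exponential shows that this is optimal. The proof applies to any flat torus. The theorem covers every \emph{closed} hypersurface with nowhere vanishing Gauss--Kronecker curvature. This is clear for $d=2$. For $d\ge3$ the Gauss map of an oriented component is a covering of $S^{d-1}$, so the component lifts to a closed hypersurface of $\R^d$. Its second fundamental form is then definite at one point, hence everywhere.

We obtain the lower bound for generic hypersurfaces. Take a piece of $\Sigma$ which, in orthonormal coordinates $x=(x',x_d)$, is a graph $x_d=f(x')$ over $3U$, where $U\subset\R^{d-1}$ is a cube and $|\nabla f|\le1/10$. Let $\vQ_j$ be the partition of $U$ into $2^{j(d-1)}$ equal cubes. Let $\psi_Q$ be rescaled translates of a fixed smooth function, with $\psi_Q=1$ near $2Q$ and $\supp\psi_Q\subset3Q$. Define $\Sigma_\omega$ by replacing $f$ with
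\[
 f_\omega=f+\eta\sum_{j\ge1}2^{-j^2}\sum_{Q\in\vQ_j}\omega_Q\psi_Q ,
\]
where the $\omega_Q$ are independent and uniformly distributed in $[-1,1]$. As $\eta\to0$ we have $\Sigma_\omega\to\Sigma$ in $C^\infty$, uniformly in $\omega$.

\begin{theorem}\label{thm2}
Let $d$ and $\Sigma$ be as in Theorem~\ref{thm1}, and let $\eta>0$ be sufficiently small. There are $0<c<C<\infty$ such that for almost every $\omega$, both inequalities in \eqref{twosided} hold on $\Sigma_\omega$ for all eigenfunctions with $\lambda>\lambda_\omega$.
\end{theorem}

Thus in every dimension \eqref{twosided} holds for a $C^\infty$-dense set of positively curved hypersurfaces. This is still short of the full conjecture. We do not prove the lower bound for a prescribed $\Sigma$, and we do not treat saddle-shaped or flat pieces.

The proof of Theorem~\ref{thm1} starts by sorting the frequencies according to their angle with $\Sigma$, and reducing to slices of codimension two. A reduction of this type is used for the paraboloid in \cite{De}, where it is traced to work of Tacy, Galkowski and Bennett--Seeger. The new step is the estimate on a slice. In \cite{BR2,De} the lattice enters through counts of points in caps, and an example in \cite{BR2} shows that good spacing alone cannot suffice when $d\ge8$. We use periodicity instead. The eigenfunction has the same norm on all lattice translates of a slice, and dispersion makes distant translates nearly orthogonal. This alone would lose a power of $\log\lambda$. We remove the loss by using only those periods which lie very close to the direction of propagation, together with induction on the dimension.

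The dispersive estimate is of a standard kind (compare \cite{BGT,BZ}), and summation over translates in the universal cover is familiar from \cite{SZ}. The coplanarity of lattice points in small caps goes back to Jarn\'ik \cite{Ja} and Connes \cite{Co}. A reduction of dimension for crowded caps is also suggested in \cite{De}.

\section{Proof of Theorem~\ref{thm1}}

\subsection{The inductive statement}
The induction requires general lattices and uniformity in $\Sigma$.

Call a lattice $\Lambda\subset\R^d$ \emph{separated} if its non-zero vectors have length at least $1$. In this section and the next, $\vE$ is the intersection of $\lambda S^{d-1}$ with a translate of a separated lattice $\Lambda$. For $S\subset\vE$, let $\vH(S)$ be the space of sums
\[
 u(x)=\sum_{n\in S}a_ne(n\cdot x),\qquad \|u\|^2=\sum|a_n|^2 .
\]
Translations act isometrically on $\vH(S)$, and $|u|$ is periodic under the dual lattice $\Lambda^*$.

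A \emph{convex patch} in $\R^d$ is a smooth immersion $X$ of the ball $\{|y|\le2\}\subset\R^{d-1}$ with definite second fundamental form. For $d=1$ it is a point. Its \emph{data} are upper bounds for the derivatives of $X$, and positive lower bounds for the singular values of $DX$ and for the absolute values of the principal curvatures. We write $\int_XF=\int_{|y|\le1}F(X(y))\,dy$. Theorem~\ref{thm1} is a consequence of the following statement.

\begin{theorem}\label{thm3}
Let $d\ge1$ and let $X$ be a convex patch in $\R^d$. Then $\int_X|u|^2\ll\|u\|^2$ for all $u\in\vH(\vE)$. The constant depends only on $d$ and the data of $X$.
\end{theorem}

For $d=1$ this is trivial, as $\#\vE\le2$. From now on $d\ge2$, and we assume Theorem~\ref{thm3} in dimension $d-1$.

Let $\xi$ be a unit vector, and let $Z$ be a smooth map from $\{|y|\le2\}\subset\R^{d-2}$ to $\R^d$. We say that $Z$ is \emph{convex as seen from $\xi$} if its orthogonal projection to $\xi^\perp$ is a convex patch in $\xi^\perp$. The data of $Z$ are those of this patch, together with bounds for the derivatives of $Z$. The key estimate, proved in Section~\ref{sec:codim2}, is as follows.

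\begin{proposition}\label{prop:key}
There is $\gamma=\gamma(d)>0$ with the following property. Let $1\le K\le C_0\lambda^{2/3}$, $n_0\in\vE$ and $S\subset\vE\cap B(n_0,K)$. If $Z$ is convex as seen from $n_0/\lambda$, then for all $u\in\vH(S)$,
\[
 \int_Z|u|^2\ll K^{1/2}K_*^{-\gamma}\|u\|^2,\qquad K_*=\min(K,\lambda K^{-3/2}).
\]
The constant depends only on $d$, $C_0$ and the data of $Z$.
\end{proposition}

When $d=2$, $Z$ is a point, and this follows from Jarn\'ik's bound $O(1+K\lambda^{-1/3})$ for the number of lattice points on an arc of length $K$. Note that there is no gain over $K^{1/2}$ at $K=\lambda^{2/3}$, so we cannot afford to lose a factor $\lambda^\epsilon$ anywhere.

\subsection{Two lemmas}
Fix a Schwartz function $\Phi\ge0$ on $\R^j$ with $\Phi\ge1$ on $B(0,4)$ and $\supp\widehat\Phi\subset B(0,1)$. Put $\Phi_r=r^{-j}\Phi(\cdot/r)$. For an exponential sum $u$ and a cube $\tau$, let $u_\tau$ be the part of $u$ with frequencies in $\tau$.

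\begin{lemma}\label{lem:loc}
Let $u$ be a finite exponential sum and $\mu$ a finite positive measure on $\R^j$. Let $\tau$ run over a grid of cubes of side $1/r$. Then
\[
 \int|u|^2\,(\mu*\Phi_r)\,dx\ll\sum_\tau\sup_z\int|u_\tau(x+z)|^2\,d\mu(x).
\]
\end{lemma}

\begin{proof}
The Fourier transform of the weight is supported in $B(0,1/r)$, so only neighbouring cubes interact. By Cauchy--Schwarz the left side is $\ll\sum_\tau\int|u_\tau|^2(\mu*\Phi_r)$. Now expand the convolution.
\end{proof}

Taking for $\mu$ a point mass, we get for $u\in\vH(\vE)$
\begin{equation}\label{ball}
 \int_{B(x,r)}|u|^2\ll r^d\max_\tau\#(\vE\cap\tau)\,\|u\|^2 .
\end{equation}
In particular the integral of $|u|^2$ over a ball of bounded radius is $O(\|u\|^2)$.

The second lemma is a Rellich-type identity. For a graph $X(x')=(x',f(x'))$ and a unit vector $\xi$, put
\[
 p(x)=x_d-f(x'),\qquad q_\xi(x')=\xi\cdot\nabla p=\xi_d-\xi'\cdot\nabla f(x'),\qquad A=10d^2 .
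\]

\begin{lemma}\label{lem:flux}
Let $S\subset\vE\cap B(\lambda\xi,\sqrt d\,\lambda\theta)$, and let $h\in C_c^\infty(\R^d)$ be non-negative. Suppose that on $\supp(h\circ X)$ we have $|\nabla f|\le1$, the function $q_\xi$ has constant sign, and $|q_\xi|\ge A\theta/2$. Then
\[
 \sup_v\int(h|v|^2)\circ X\,dx'\ll\sup_v\int\big(\theta^{-1}|\xi\cdot\nabla h|+|\nabla h|\big)|v|^2\,dx,
\]
where $v$ runs over the unit vectors of $\vH(S)$.
\end{lemma}

\begin{proof}
Denote the left side by $G$. We have $\nabla v=2\pi i\lambda(\xi v+\theta\mathbf v)$, where the components of $\mathbf v$ lie in $\vH(S)$ and have norm at most $\sqrt d$. The vector field
\[
 \mathbf J=(2\pi\lambda)^{-1}\operatorname{Im}(\bar v\nabla v)=\xi|v|^2+\theta\operatorname{Re}(\bar v\mathbf v)
\]
is divergence free. The divergence theorem on $\{p>0\}$ gives
\[
 \Big|\int(h\,\mathbf J\cdot\nabla p)\circ X\,dx'\Big|\le\int|\mathbf J\cdot\nabla h|\,dx .
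\]
Since $|\nabla p|\le2$, the left side is at least $\frac12A\theta\int(h|v|^2)\circ X-2d^{3/2}\theta G$. Take the supremum over $v$, and apply Cauchy--Schwarz to the term containing $\mathbf v$ on the right.
\end{proof}

\subsection{Decomposition according to the angle}
We now deduce Theorem~\ref{thm3} from Proposition~\ref{prop:key}. We may assume that $\lambda$ is large, since otherwise $\#\vE\ll1$.

Cut the patch into boundedly many pieces and apply rigid motions. It then suffices to treat a graph $X(x')=(x',f(x'))$ over $|x'|\le r$, where $r$ is a small constant, $\nabla f(0)=0$ and $\nabla^2f>0$. Cutting off the remainder in the second order Taylor expansion, we extend $f$ to $\R^{d-1}$ so that $\nabla^2f\ge c>0$, all derivatives of order at least two are bounded, and $|\nabla f|\le1/10$ for $|x'|\le3r$. Let $\chi(x')$ be a cutoff equal to $1$ for $|x'|\le r$ and supported in $|x'|\le2r$.

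Let $\theta$ run over the powers of $2$ in $[\theta_*,\theta_0]$. Here $\theta_0$ is a small constant and $\lambda^{-1/3}\le\theta_*<2\lambda^{-1/3}$. Consider nested grids of cubes $\tau$ of side $\lambda\theta$. For each cube meeting $\vE$ choose $n_\tau\in\vE\cap\tau$, and put $\xi_\tau=n_\tau/\lambda$ and $q_\tau=q_{\xi_\tau}$.

Fix a smooth function $0\le\beta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set $\beta_\tau=\beta(q_\tau/A\theta)$. Put $\chi_\tau=1-\beta_\tau$ if $\theta=\theta_0$, and $\chi_\tau=\beta_{\hat\tau}-\beta_\tau$ if $\theta<\theta_0$, where $\hat\tau$ is the parent of $\tau$. By telescoping,
\begin{equation}\label{layers}
 u=\sum_{\theta}\ \sum_{\tau\text{ of side }\lambda\theta}\chi_\tau u_\tau+\sum_{\tau\text{ of side }\lambda\theta_*}\beta_\tau u_\tau .
\end{equation}
For $|x'|\le3r$ we have $|q_\tau-q_{\hat\tau}|\le4\sqrt d\,\theta\le A\theta$. Hence, for $\theta<\theta_0$,
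\begin{equation}\label{supp}
 A\theta\le|q_\tau|\le5A\theta\qquad\text{on }\supp(\chi\chi_\tau).
\end{equation}

The layer $\theta=\theta_0$ of \eqref{layers} has $O(1)$ terms, and $|q_\tau|\ge A\theta_0$ on their supports. Lemma~\ref{lem:flux}, applied to each sign of $q_\tau$, and \eqref{ball} show that this layer has norm $O(\|u\|)$ on the graph.

Write any other layer, including the last sum in \eqref{layers}, as $\sum_\tau\kappa_\tau u_\tau$, with cubes of side $\lambda\theta$. Let
\[
 G=\max_\tau\ \sup\Big\{\int_{\supp(\chi\kappa_\tau)}|v\circ X|^2\,dx' :\ v\in\vH(\vE\cap\tau),\ \|v\|=1\Big\}.
\]
We claim that
\begin{equation}\label{orth}
 \int\chi^2\Big|\sum_\tau\kappa_\tau\,u_\tau\circ X\Big|^2dx'\ll G\|u\|^2 .
\end{equation}

Suppose that $D=|n_\tau-n_{\tau'}|\ge40A\lambda\theta$. On the support of $\chi\kappa_\tau\kappa_{\tau'}$, the normal component of $n_\tau-n_{\tau'}$ is at most $10A\lambda\theta\le D/4$. So the phase $(n_\tau-n_{\tau'})\cdot X(x')$ has gradient $\gg D$ there, while all its derivatives are $O(D)$. Write $u_\tau=e(n_\tau\cdot x)\tilde u_\tau$ and integrate by parts $d+1$ times. A derivative falling on a cutoff costs $O(\theta^{-1})$, and $\theta^{-1}\le\lambda\theta$. A derivative falling on $\tilde u_\tau$ costs $O(\lambda\theta)$ and replaces $u_\tau$ by elements of $\vH(\vE\cap\tau)$ of norm $O(\|u_\tau\|)$. By Cauchy--Schwarz, the term $(\tau,\tau')$ in \eqref{orth} is therefore
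\[
 \ll G\Big(1+\frac{|n_\tau-n_{\tau'}|}{\lambda\theta}\Big)^{-d-1}\|u_\tau\|\,\|u_{\tau'}\| .
\]
This bound is trivial for the remaining pairs. Schur's test now gives \eqref{orth}.

\subsection{Estimating a layer}
We shall prove that
\begin{equation}\label{Gbound}
 G\ll g(\theta):=\min(\theta^{-2},\lambda\theta^3)^{-\gamma}.
\end{equation}
Since $\sum_\theta g(\theta)^{1/2}\ll1$, Theorem~\ref{thm3} will then follow from \eqref{layers} and \eqref{orth}.

Fix $\tau$, write $\xi=\xi_\tau$, and let $T=\{|x'|\le3r:\ |q_\tau(x')|\le7A\theta\}$. We first show that if $S\subset\vE\cap\tau$ has diameter $O(\theta^{-2})$, then
\begin{equation}\label{strip}
 \int_T|w\circ X|^2\,dx'\ll g(\theta)\|w\|^2,\qquad w\in\vH(S).
\end{equation}

If $T$ is not empty, then $|\xi_d|\le1/5$ and so $|\xi'|\ge1/2$. Rotate the coordinates $x'=(x_1,y)$ so that $\xi'$ points along the first axis. Then $\partial_1q_\tau\le-c/2$, and the equation $q_\tau=b$ has a unique solution $x_1=t_b(y)$. Put $Z_b(y)=X(t_b(y),y)$.

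Along $Z_0$, the vector $\xi$ is tangent to the hypersurface and uniformly transverse to $Z_0$. The projection of $Z_0$ to $\xi^\perp$ is thus an immersion, with the same normal $\nu$ as the hypersurface. Its second fundamental form $(\partial_i\partial_jZ_0\cdot\nu)$ is a restriction of that of $X$, and is therefore uniformly definite. So $Z_0$ is convex as seen from $\xi$, with controlled data. If $\theta_0$ is small enough, the same is true of $Z_b$ for $|b|\le7A\theta_0$, as seen from any unit vector within $\sqrt d\,\theta_0$ of $\xi$.

Apply Proposition~\ref{prop:key} with $n_0\in S$ and $K\asymp\theta^{-2}\le\lambda^{2/3}$. This gives
\[
 \int_T|w\circ X|^2\,dx'\ll\int_{|b|\le7A\theta}\Big(\int_{Z_b}|w|^2\Big)db\ll\theta\cdot\theta^{-1}g(\theta)\|w\|^2,
\]
which is \eqref{strip}.

For the last sum in \eqref{layers} we have $\lambda\theta_*\ll\theta_*^{-2}$, so \eqref{strip} is already \eqref{Gbound}. For the other layers we use \eqref{supp}, and apply Lemma~\ref{lem:flux} with
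\[
 h(x)=\chi_1(x')\,\beta_1(\pm q_\tau(x')/A\theta)\,\beta(p(x)/\theta^2).
\]
Here $\chi_1\ge0$ equals $1$ for $|x'|\le2r$ and vanishes for $|x'|\ge5r/2$, while $\beta_1\ge0$ equals $1$ on $[1,5]$ and is supported in $[\frac12,6]$. Since $|\xi\cdot\nabla p|\ll\theta$ on $\supp h$, we have $|\xi\cdot\nabla h|\ll\theta^{-1}$ and $|\nabla h|\ll\theta^{-2}$. It therefore suffices to bound $\theta^{-2}\int_{\supp h}|v|^2$ for unit vectors $v\in\vH(\vE\cap\tau)$.

Let $\mu$ be the image under $X$ of Lebesgue measure on $T$. For $x\in\supp h$ we have $\mu(B(x,4\theta^2))\gg\theta^{2(d-1)}$, so that $\mu*\Phi_{\theta^2}(x)\gg\theta^{-2}$. Lemma~\ref{lem:loc} and \eqref{strip} now give
\[
 \theta^{-2}\int_{\supp h}|v|^2\ll\int|v|^2\,(\mu*\Phi_{\theta^2})\ll g(\theta).
\]
This proves \eqref{Gbound}, and with it Theorem~\ref{thm3}, subject to Proposition~\ref{prop:key}.

\section{The estimate in codimension two}\label{sec:codim2}

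We turn to Proposition~\ref{prop:key}. Choose coordinates $x=(x_1,x^\perp)$ with $n_0=\lambda e_1$, and put $m=d-1$. Since $\|u\|_\infty\ll K^{d/2}\|u\|$, we may assume that $K$ is large. Then $\lambda$ is large and $K/\lambda$ is small.

After cutting $Z$ into boundedly many pieces, translating, and rotating about $e_1$, we may assume that
\[
 Z(y)=(g_1(y),y,g_2(y)),\qquad y\in\R^{m-1},\quad |y|\le4r .
\]
Here $r$ is a small constant, $\nabla^2g_2$ is definite, and $|Z|,|\nabla g_2|\le1/10$. We have to bound the integral over $|y|\le r$. Let $\Gamma=\{(y,g_2(y)):|y|\le r\}\subset\R^m$, and let $\Gamma_\rho$ be its $3\rho$-neighbourhood.

\subsection{Lattice points in small caps}

\begin{lemma}\label{lem:cramer}
Let $V$ be spanned by vectors $w_i\in\Lambda$ with $|w_i|\le R$, where $R\ge1$. If $\ell$ is a linear form with $|\ell(w_i)|\le H$, then $|\ell(w)|\ll HR^{d-1}|w|$ for all $w\in V$.
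\end{lemma}

\begin{proof}
Extract a basis of $V$ from the $w_i$. It generates a separated lattice in $V$, whose covolume is therefore $\gg1$. By Cramer's rule, the coordinates of $w$ in this basis are $O(R^{d-1}|w|)$.
\end{proof}

\begin{lemma}\label{lem:jarnik}
Let $S'\subset\vE$ have diameter $O(R)$, where $R\ge1$ and $R^{d+1}/\lambda$ is sufficiently small. If $n_1\in S'$, there is a unit vector $\xi_1=n_1/\lambda+O(R^{d+1}/\lambda)$ orthogonal to $S'-n_1$.
\end{lemma}

\begin{proof}
For $w\in S'-n_1$ we have $|w\cdot n_1|=|w|^2/2\ll R^2$. By Lemma~\ref{lem:cramer}, the projection of $n_1/\lambda$ to the span of these vectors has length $O(R^{d+1}/\lambda)$. Subtract this projection and normalize.
\end{proof}

The induction hypothesis is used only in the next lemma.

\begin{lemma}\label{lem:mass}
If $R=1/\rho\ge1$ and $R^{d+1}/\lambda$ is sufficiently small, then
\[
 \int_{\Gamma_\rho}|u(0,z)|^2\,dz\ll\rho\|u\|^2,\qquad u\in\vH(S).
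\]
\end{lemma}

\begin{proof}
Let $\mu$ be the measure $dy$ on the graph of $g_2$ over $|y|\le2r$. Then $\mu*\Phi_\rho\gg\rho^{-1}$ on $\Gamma_\rho$. The map $n\mapsto n^\perp$ is bi-Lipschitz on $S$. By Lemma~\ref{lem:loc} in $\R^m$, it is therefore enough to show that
\[
 \int|v(0,z)|^2\,d\mu(z)\ll\|v\|^2
\]
when $v\in\vH(S')$ and $S'\subset S$ has diameter $O(R)$.

Take $n_1$ and $\xi_1$ as in Lemma~\ref{lem:jarnik}, and let $V$ be the span of $S'-n_1$. The function $e(-n_1\cdot x)v(x)$ is constant in the direction $\xi_1$. Its frequencies lie in $\Lambda\cap V$, and on the sphere $\{w\in\xi_1^\perp:|w+n_1|=\lambda\}$. Adjoining an orthonormal basis of $\xi_1^\perp\cap V^\perp$ extends $\Lambda\cap V$ to a separated lattice in $\xi_1^\perp$. As $\xi_1$ is close to $e_1$, the graph of $g_2$ projects to a convex patch in $\xi_1^\perp$ with controlled data. Multiply by an exponential to centre the sphere, and apply Theorem~\ref{thm3} in dimension $d-1$.
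\end{proof}

\subsection{Periods close to a line}
For given $R$, let
\[
 N(s)=\#\{k\in\Lambda^*:\ |k_1|\le s,\ |k^\perp|\le1/R\}.
\]
The next lemma finds a scale $R$ at which these periods are evenly spread along the first axis.

\begin{lemma}\label{lem:periods}
Let $L_0\ge1$ and $R_0\ge2$. There is $R$ with $R_0\le R\le R_0^{(10d)^{d+1}}$ such that, with $L=L_0R^{-3/2}$ and $s_0=L_0R^{-4d}$, we have for all $s\ge1$
\[
 \frac{N(s)}{N(L)}\ll
 \begin{cases} s/L,& s\ge s_0,\\ R^m s/L,& s<s_0.\end{cases}
\]
\end{lemma}

\begin{proof}
For any lattice and any symmetric convex body $\mathcal C$, the number of lattice points in $t\mathcal C$, $t\ge1$, is at most $O(t^d)$ times the number in $\mathcal C$. To see this, cover $t\mathcal C$ by translates of $\frac12\mathcal C$ and take differences. Consequently
\[
 N(s)\asymp\sum_{k\in\Lambda^*}\exp\big(-\pi(k_1^2/s^2+R^2|k^\perp|^2)\big).
\]
Poisson summation, followed by the same comparison for $\Lambda$, gives
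\[
 N(s)\asymp\operatorname{covol}(\Lambda)\,sR^{-m}N^*(s),\qquad
 N^*(s)=\#\{w\in\Lambda:|w_1|\le1/s,\ |w^\perp|\le R\}.
\]
We have $N^*(L)\ge1$, and $N^*(s)\ll R^m$ for $s\ge1$ since $\Lambda$ is separated. This proves the second bound for every $R$.

Let $V(R)$ be the span of the $w\in\Lambda$ with $|w|\le2R$ and $L_0|w_1|\le R^{4d}$. Put $R_{i+1}=R_i^{10d}$. The spaces $V(R_i)$ increase, so $V(R_i)=V(R_{i+1})$ for some $0\le i\le d$. Take $R=R_{i+1}$.

Suppose $s\ge\max(1,s_0)$, and let $w$ be counted by $N^*(s)$. Then $|w|\le2R$ and $w\in V(R)=V(R_i)$. By Lemma~\ref{lem:cramer},
\[
 L_0|w_1|\ll R_i^{5d}|w|\ll R^{3/2},
\]
that is, $|w_1|\ll1/L$. Hence $N^*(s)\ll N^*(L)$, which is the first bound.
\end{proof}

\subsection{Oscillatory integrals on translates}
We use H\"ormander's theorem (\cite{Ho}, \cite[Theorem 2.1.1]{So}) in the following form. Let $\Theta$ and $a$ be smooth on $\R^j\times\R^j$, with $\Theta$ real, $a$ compactly supported and $|\det\nabla_y\nabla_{y'}\Theta|\ge c$ on $\supp a$. Then the operator with kernel $a(y,y')e(t\Theta(y,y'))$ has $L^2$ norm $O(|t|^{-j/2})$. The constant depends only on $c$, the size of the support, and finitely many derivatives of $\Theta$ and $a$.

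Let $\Omega(\zeta)=\sqrt{\lambda^2-|\zeta|^2}$ for $\zeta\in\R^m$. Let $\psi(\zeta)=\beta(|\zeta|)$, and let $c_1$ be a small constant. Define
\[
 Ea(x)=\int e\big(x_1\Omega(\zeta)+x^\perp\cdot\zeta\big)\psi(\zeta/c_1\lambda)\,a(\zeta)\,d\zeta .
\]
Let $\chi(y)$ equal $1$ for $|y|\le r$ and vanish for $|y|\ge2r$. For $k\in\R^d$ define an operator $T_k:L^2(\R^m)\to L^2(\R^{m-1}\times[0,1/K])$ by
\[
 T_ka(y,t)=\chi(y)\,Ea(Z(y)+te_d+k).
\]

\begin{lemma}\label{lem:disp}
We have $\|T_k\|\ll1$. Moreover there is a constant $C_2$ such that if $l=k-k'$ satisfies $|l^\perp|\le2$ and $|l_1|\ge C_2$, then
\[
 \|T_kT_{k'}^*\|\ll K^{-1}(\lambda/|l_1|)^{1/2}.
\]
\end{lemma}

\begin{proof}
Translation by $k$ only modulates $a$, so for the first bound we may take $k=0$. After the substitution $\zeta=\lambda\zeta'$, the phase is $\lambda$ times
\[
 g_1(y)\sqrt{1-|\zeta'|^2}+(y,g_2(y)+t)\cdot\zeta' .
\]
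Its mixed Hessian in $(y,t)$ and $\zeta'$ has determinant $1+O(c_1)$. H\"ormander's theorem, with a cutoff to $|t|\le2$, gives $\|T_0a\|\ll\lambda^{m/2}\|a(\lambda\,\cdot)\|_2=\|a\|_2$.

The kernel of $T_kT_{k'}^*$ is $\chi(y)\chi(y')\vK_1(x)$, where
\[
 x=Z(y)-Z(y')+(t-t')e_d+l
\]
and
\[
 \vK_1(x)=\int e\big(x_1\Omega(\zeta)+x^\perp\cdot\zeta\big)\psi(\zeta/c_1\lambda)^2\,d\zeta .
\]
This is $\lambda^m$ times the Fourier transform, at $-\lambda x$, of a fixed smooth density on a small cap of $S^{d-1}$ around $e_1$. Stationary phase \cite[Theorem 1.2.1]{So} gives, for the $x$ in question,
\[
 \vK_1(x)=(\lambda/|l_1|)^{m/2}\,e\big(\lambda\sgn(x_1)|x|\big)\,b(x),
\]
where $b$ and its derivatives are uniformly bounded. We have
\[
 \sgn(x_1)|x|=x_1+\frac{\Theta}{l_1},\qquad
 \Theta=\frac{l_1|x^\perp|^2}{x_1+\sgn(x_1)|x|}=\frac12|x^\perp|^2+O(|l_1|^{-1}),
\]
and the last estimate holds with all derivatives in $y,y'$.

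The factor $e(\lambda x_1)$ is a unimodular function of $y$ times one of $y'$, so it may be dropped. The mixed Hessian of $\frac12|x^\perp|^2$ in $y,y'$ is $-I-\nabla g_2(y)\otimes\nabla g_2(y')$. Hence that of $\Theta$ is uniformly non-degenerate if $C_2$ is large. For fixed $t,t'$, H\"ormander's theorem in $m-1$ variables bounds the norm by
\[
 O\big((\lambda/|l_1|)^{m/2}(\lambda/|l_1|)^{-(m-1)/2}\big).
\]
(For $m=1$ this is just the pointwise bound.) Since $t,t'$ range over an interval of length $1/K$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
Put
\[
 I(u)=\int_0^{1/K}\int_{|y|\le r}|u(Z(y)+te_d)|^2\,dy\,dt .
\]
The one-dimensional Sobolev inequality gives
\begin{equation}\label{sob}
 \int_{|y|\le r}|u\circ Z|^2\,dy\ll K\big(I(u)+I(K^{-1}\partial_du)\big),
\end{equation}
and $K^{-1}\partial_du$ is an element of $\vH(S)$ of norm $O(\|u\|)$. So it suffices to bound $I(u)$ for all $u\in\vH(S)$ with $\|u\|=1$.

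Let $\delta=(10d)^{-d-2}$, and let $C_1$ be a large constant. Apply Lemma~\ref{lem:periods} with $L_0=\lambda/K$ and $R_0=\max(C_1,K_*^\delta)$. As $K_*\gg1$, we obtain $R\ge C_1$ with
\begin{equation}\label{Rsize}
 K_*^\delta\le R\ll K_*^{1/(10d)}.
\end{equation}
Put $\rho=1/R$ and $L=\lambda K^{-1}R^{-3/2}$. For large $K$ we have $L\ge1$ and $K\rho\ge K^{1/2}$, and Lemma~\ref{lem:mass} applies. Let
\[
 \vP=\{k\in\Lambda^*:\ |k_1|\le L,\ |k^\perp|\le\rho\}.
\]
By periodicity,
\begin{equation}\label{average}
 I(u)=\frac1{N(L)}\sum_{k\in\vP}I(u(\cdot+k)).
\end{equation}

We next show that on all these translates, $u$ is essentially determined by its values on $\{0\}\times\Gamma_\rho$. Every $n\in S$ satisfies $n\cdot e_1=\Omega(n^\perp)$ and $|n^\perp|\le K$. Hence
\[
 u(x)=\int\vK_0(x_1,x^\perp-z)\,u(0,z)\,dz,
\]
where
\[
 \vK_0(x)=\int e\big(x_1\Omega(\zeta)+x^\perp\cdot\zeta\big)\psi(\zeta/K)\,d\zeta .
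\]
As $|\nabla\Omega|\le3K/\lambda$ for $|\zeta|\le2K$, integration by parts gives
\begin{equation}\label{tail}
 |\vK_0(x)|\ll_j K^m(K|x^\perp|)^{-j}\qquad\text{for }|x^\perp|\ge6|x_1|K/\lambda
\end{equation}
and every $j$.

Let $x=Z(y)+te_d+k$, with $|y|\le r$, $0\le t\le1/K$ and $k\in\vP$. Then $x^\perp$ is within $2\rho$ of $\Gamma$, so $|x^\perp-z|\ge\rho$ for $z\notin\Gamma_\rho$. Also
\[
 6|x_1|K/\lambda\le6R^{-3/2}+6K/\lambda\le\rho,
\]
since $C_1$ and $K$ are large. By \eqref{tail}, the points $z\notin\Gamma_\rho$ contribute $O(K^{d/2}(K\rho)^{m-j})$ to $u(x)$, which is $O(K^{-1})$ for large $j$. The remaining part of $u(x)$ is $Ea(x)$, where $a$ is $\psi(\cdot/K)$ times the Fourier transform of $1_{\Gamma_\rho}u(0,\cdot)$. By Lemma~\ref{lem:mass} we have $\|a\|_2^2\ll\rho$.

From \eqref{average} and Schur's test for the operator matrix $(T_kT_{k'}^*)$, we get
\begin{equation}\label{schur}
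 I(u)\ll\frac1{N(L)}\sum_{k\in\vP}\|T_ka\|^2+K^{-3}\ll\rho P+K^{-3},
\end{equation}
where
\[
 P=\frac1{N(L)}\max_{k\in\vP}\sum_{k'\in\vP}\|T_kT_{k'}^*\| .
\]
For given $k$, the number of $k'\in\vP$ with $|k_1-k_1'|\le s$ is $O(N(s))$. Summing over dyadic $s$ and using Lemmas~\ref{lem:disp} and~\ref{lem:periods},
\begin{align*}
 P&\ll\frac{N(1)}{N(L)}+\sum_{1\le s\le4L}\frac{N(s)}{N(L)}\,\frac1K\Big(\frac\lambda s\Big)^{1/2}\\
 &\ll\frac{R^m}{L}+\frac{\lambda^{1/2}}{KL}\big(L^{1/2}+R^ms_0^{1/2}\big)
 \ll\frac{R^{d+1/2}K}{\lambda}+\frac{R^{3/4}}{K^{1/2}} .
\end{align*}
In the last step we used $R^ms_0^{1/2}\le L^{1/2}$. Combining this with \eqref{sob}, \eqref{schur} and \eqref{Rsize}, we find
\[
 \int_{|y|\le r}|u\circ Z|^2\,dy\ll K^{1/2}\Big(\frac{R^{d-1/2}}{K_*}+R^{-1/4}\Big)\ll K^{1/2}K_*^{-\delta/4}.
\]
This is Proposition~\ref{prop:key} with $\gamma=\delta/4$. The induction is complete, and Theorem~\ref{thm1} is proved.
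\qed

\section{Proof of Theorem~\ref{thm2}}

Now $\vE=\Z^d\cap\lambda S^{d-1}$, and $\|\varphi\|=\|\varphi\|_2$. For small $\eta$ the hypersurfaces $\Sigma_\omega$ are covered by convex patches whose data are independent of $\omega$. So the upper bound holds uniformly in $\omega$, by Theorem~\ref{thm3}. For the lower bound we use two known results.

\begin{enumerate}
\item[(a)] \emph{Observability} (\cite{Co}; see also \cite{AM}). For every $r>0$ there is $c_r>0$ such that $\int_{B(x,r)}|\varphi|^2\ge c_r\|\varphi\|^2$ for all $x$ and all eigenfunctions $\varphi$ on $\TT^d$.
\item[(b)] \emph{The matrix Bernstein inequality} \cite[Theorem 1.4]{Tr}. Let $Y_i$ be independent Hermitian $N\times N$ matrices of mean zero, with $\|Y_i\|\le b$ and $\|\sum\mathbb EY_i^2\|\le\sigma^2$. The probability that $\sum Y_i$ has an eigenvalue $\ge t$ is at most $N\exp(-t^2/(2\sigma^2+2bt/3))$.
\end{enumerate}

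Let $\lambda$ be large, and put
\[
 j=\lfloor(\log\lambda)^{1/3}\rfloor,\qquad\delta=2^{-j},\qquad\epsilon=\eta2^{-j^2},\qquad\theta=\delta^{1/(d+5)}.
\]
Then $\epsilon=\lambda^{-o(1)}$, $\epsilon=o(\delta)$, $\delta=o(\theta)$, and $\theta^{-1}$ grows faster than any power of $\log\lambda$.

Let $X(x')=(x',f_\omega(x'))$, with unit normal $\nu(x')$, and define $p$ and $q_\xi$ using $f_\omega$. To suppress the nearly tangential frequencies, put
\[
 \varphi^\sharp(x)=\sum_{n\in\vE}\widehat\varphi(n)\,\alpha_n(x')\,e(n\cdot x),\qquad\alpha_n(x')=\big(n\cdot\nu(x')/\lambda\big)^2 .
\]
This is a sum of $d^2$ eigenfunctions of norm at most $\|\varphi\|$, with coefficients $\nu_i\nu_k$. Consider the non-negative Hermitian forms
\[
 H_Q(\varphi)=\int_{2Q}|\varphi^\sharp\circ X|^2\,dx'\quad(Q\in\vQ_j),\qquad H=\sum_{Q\in\vQ_j}H_Q .
\]
By Theorem~\ref{thm3}, $\|H\|\ll1$.

\subsection{Reduction to a lower bound for $H$}
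Let $(g^{ik})$ be the inverse of the matrix $(\partial_iX\cdot\partial_kX)$, and let
\[
 \mathcal D=1+(2\pi\lambda)^{-2}\sum g^{ik}\partial_i\partial_k .
\]
The tangential component of $n\in\vE$ has squared length $\lambda^2(1-\alpha_n)$. Direct differentiation and Theorem~\ref{thm3} therefore show that $\mathcal D(\varphi\circ X)-\varphi^\sharp\circ X$ has $L^2$ norm $O(\lambda^{-1}\|\varphi\|)$.

Let $\chi\ge0$ equal $1$ on $2U$ and be supported inside $3U$. The function $\mathcal D^*(\chi\,\varphi^\sharp\circ X)$ is a sum of boundedly many terms, each a bounded function times the restriction of an eigenfunction of norm $O(\|\varphi\|)$. So its $L^2$ norm is $O(\|\varphi\|)$. Integrating by parts, we get
\[
 H(\varphi)\ll\int\chi|\varphi^\sharp\circ X|^2\,dx'\ll\|\varphi\|_{L^2(\Sigma_\omega)}\|\varphi\|+\lambda^{-1}\|\varphi\|^2 .
\]
It remains to prove that almost surely $H(\varphi)\gg\|\varphi\|^2$ for all $\varphi$ and all large $\lambda$.

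\subsection{Concentration}
We first claim that
\begin{equation}\label{HQ}
 \|H_Q\|\ll\theta^4 .
\end{equation}
By Lemma~\ref{lem:jarnik}, the points of $\vE$ in a cube of side $O(1/\delta)$ lie in a hyperplane, hence on a sphere of dimension $d-2$. Being $1$-separated, they number $O(\delta^{2-d})$. So \eqref{ball} gives
\begin{equation}\label{smallball}
 \int_{B(x,O(\delta))}|v|^2\ll\delta^2\|v\|^2,\qquad v\in\vH(\vE).
\end{equation}

Let $\|\varphi\|=1$, and let $x_Q'$ be the centre of $Q$. Replacing $\alpha_n(x')$ by $\alpha_n(x_Q')$ turns $\varphi^\sharp$ into an eigenfunction $v$. By Theorem~\ref{thm3}, the error has $L^2$ norm $O(\delta)$ on $X(2Q)$. Decompose $v$ over cubes $\tau$ of side $\lambda\theta$, and define $q_\tau$ as before.

The cubes with $|q_\tau(x_Q')|\le A\theta$ together contribute an eigenfunction of norm $O(\theta^2)$, to which we apply Theorem~\ref{thm3}. For each of the $O(\theta^{-d})$ other cubes, use Lemma~\ref{lem:flux}, with $h$ a bump function on a ball of radius $O(\delta)$ around $X(2Q)$. By \eqref{smallball},
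\[
 \int_{2Q}|v_\tau\circ X|^2\,dx'\ll\theta^{-1}\delta^{-1}\delta^2\|v_\tau\|^2 .
\]
Thus $H_Q(\varphi)\ll\delta^2+\theta^4+\theta^{-d-1}\delta\ll\theta^4$, which proves \eqref{HQ}.

Let $\overline H_Q$ be the average of $H_Q$ over the single variable $\omega_Q$. Split $\vQ_j$ into $3^{d-1}$ classes, in each of which the cubes $3Q$ have disjoint interiors. Fix a class, and condition on all the variables not belonging to it. For $Q$ in the class, $H_Q$ then depends only on $\omega_Q$. So the matrices $Y_Q=\overline H_Q-H_Q$ are independent and have mean zero. By \eqref{HQ}, $\|Y_Q\|\ll\theta^4$ and
\[
 \Big\|\sum\mathbb EY_Q^2\Big\|\le\Big\|\sum\mathbb EH_Q^2\Big\|\ll\theta^4\Big\|\sum\mathbb EH_Q\Big\|\ll\theta^4 .
\]
Apply (b) with $t=\theta$ to each class. Outside an event of probability $O(\lambda^d\exp(-c\theta^{-2}))$, we obtain
\begin{equation}\label{conc}
 H\ge\sum_{Q\in\vQ_j}\overline H_Q-3^{d-1}\theta\,\mathrm{Id}.
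\end{equation}
These probabilities are summable over $\lambda^2\in\mathbb N$. By the Borel--Cantelli lemma, \eqref{conc} holds almost surely for all large $\lambda$.

\subsection{The averaged form}
We finish by showing that $\sum_Q\overline H_Q(\varphi)\gg1$ for every $\omega$, all large $\lambda$ and all $\varphi$ with $\|\varphi\|=1$.

Varying $\omega_Q$ translates the graph over $2Q$ vertically, and leaves $\nu$ unchanged there. Hence $\overline H_Q(\varphi)$ is $(2\epsilon)^{-1}$ times the integral of $|\varphi^\sharp|^2$ over the slab $\{x'\in2Q,\ |p+\epsilon\omega_Q|\le\epsilon\}$. Let $0\le\kappa_Q\le1$ be rescaled cutoffs, equal to $1$ on $\frac32Q$ and supported in $2Q$. Put
\[
 w(x)=\frac1{2\epsilon}\sum_{Q\in\vQ_j}\kappa_Q(x')\,\beta\Big(\frac{2(p(x)+\epsilon\omega_Q)}{\epsilon}\Big).
\]
Then
\[
 \sum_Q\overline H_Q(\varphi)\ge\int w|\varphi^\sharp|^2\,dx=\sum_{n,n'}\widehat\varphi(n)\overline{\widehat\varphi(n')}\,\mathcal M(n,n'),
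\]
where
\[
 \mathcal M(n,n')=\int w\,\alpha_n\alpha_{n'}\,e((n-n')\cdot x)\,dx .
\]
The derivatives of $w$ of any fixed order are at most $\lambda^{o(1)}$. So $|\mathcal M(n,n')|\le\lambda^{o(1)}(1+|n-n'|)^{-d-2}$.

Let $J=\lambda^{1/(d+3)}$. A randomly translated grid of cubes $\tau$ of side $J$ separates $n$ from $n'$ with probability $O(|n-n'|/J)$. Hence there is a grid for which the separated pairs contribute at most $\lambda^{o(1)}/J=o(1)$.

Let $n,n'$ lie in the same cube $\tau$, and write $\xi=\xi_\tau$. Then $\alpha_n=(\xi\cdot\nu)^2+O(J/\lambda)$, likewise for $n'$, and $(n-n')\cdot\xi=O(J^2/\lambda)$. Therefore
\[
 \mathcal M(n,n')=\int W_\xi(x)\,e((n-n')\cdot x)\,dx+O(\lambda^{o(1)}J^2/\lambda),
\]
where
\[
 W_\xi(x)=\frac12\int_{-1}^1\big(w\,(\xi\cdot\nu)^4\big)(x+s\xi)\,ds\ge0 .
\]
Each cube contains $O(J^d)$ frequencies, so the errors sum to at most $\lambda^{o(1)}J^{d+2}/\lambda=o(1)$. We have shown that
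\begin{equation}\label{last}
 \sum_Q\overline H_Q(\varphi)\ge\sum_\tau\int W_{\xi_\tau}|\varphi_\tau|^2\,dx-o(1).
\end{equation}

For every unit vector $\xi$, there is a point $x_0\in\Sigma_\omega$ over $\frac12U$ at which $|q_\xi|\gg1$. This is clear if $|\xi'|\le1/2$. Otherwise it holds because the derivative of $q_\xi$ along $\xi'$ is bounded away from zero.

Consequently there is a fixed $r>0$ such that every line in the direction $\xi$ through $B(x_0,r)$ crosses $\Sigma_\omega$ near $x_0$, at an angle $\gg1$, over some $Q\in\vQ_j$. Since $\epsilon=o(\delta)$, such a line traverses the whole slab $|p+\epsilon\omega_Q|\le\epsilon/2$ while remaining over $\frac32Q$. This takes a length $\gg\epsilon$, along which $w\ge1/(2\epsilon)$. Hence $W_\xi\gg1$ on $B(x_0,r)$.

By (a), the sum on the right of \eqref{last} is $\gg\sum_\tau\|\varphi_\tau\|^2=1$. Together with \eqref{conc}, this proves Theorem~\ref{thm2}.
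\qed

\begin{thebibliography}{99}

\bibitem{AM} N. Anantharaman and F. Maci\`a, \emph{Semiclassical measures for the Schr\"odinger equation on the torus}, J. Eur. Math. Soc. 16 (2014), 1253--1288.

\bibitem{BR1} J. Bourgain and Z. Rudnick, \emph{Restriction of toral eigenfunctions to hypersurfaces}, C. R. Math. Acad. Sci. Paris 347 (2009), 1249--1253.

\bibitem{BR2} J. Bourgain and Z. Rudnick, \emph{Restriction of toral eigenfunctions to hypersurfaces and nodal sets}, Geom. Funct. Anal. 22 (2012), 878--937.

\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Restrictions of the Laplace--Beltrami eigenfunctions to submanifolds}, Duke Math. J. 138 (2007), 445--486.

\bibitem{BGSZ} N. Burq, P. Germain, M. Sorella and H. Zhu, \emph{Trace and observability inequalities for Laplace eigenfunctions on the torus}, arXiv:2507.16599.

\bibitem{BZ} N. Burq and C. Zuily, \emph{Concentration of Laplace eigenfunctions and stabilization of weakly damped wave equation}, arXiv:1503.02058.

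\bibitem{Co} B. Connes, \emph{Sur les coefficients des s\'eries trigonom\'etriques convergentes sph\'eriquement}, C. R. Acad. Sci. Paris S\'er. A 283 (1976), 159--161.

\bibitem{De} C. Demeter, \emph{On the Bourgain--Rudnick eigenfunction restriction conjecture in four dimensions}, arXiv:2611.29806.

\bibitem{HR} H. Hezari and G. Rivi\`ere, \emph{Equidistribution of toral eigenfunctions along hypersurfaces}, arXiv:1801.07858.

\bibitem{Ho} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. 11 (1973), 1--11.

\bibitem{Hu} R. Hu, \emph{$L^p$ norm estimates of eigenfunctions restricted to submanifolds}, Forum Math. 21 (2009), 1021--1052.

\bibitem{Ja} V. Jarn\'ik, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. 24 (1926), 500--518.

\bibitem{So} C. D. Sogge, \emph{Fourier integrals in classical analysis}, Cambridge University Press, 1993.

\bibitem{SZ} C. D. Sogge and S. Zelditch, \emph{On eigenfunction restriction estimates and $L^4$-bounds for compact surfaces with nonpositive curvature}, in Advances in Analysis: The Legacy of Elias M. Stein, Princeton University Press, 2014.

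\bibitem{Tr} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012), 389--434.

\bibitem{ZZ} C. Zhang and Z. Zhu, \emph{Restriction estimates for toral eigenfunctions and lattice points in spherical regions}, arXiv:2606.08650.

\end{thebibliography}

\end{document}
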